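\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\vol}{{\rm vol}}

\title{Inhomogeneous Extremally Ricci-pinched $G_2$-structures\\ on Compact 7-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Extremally Ricci-pinched (ERP) $G_2$-structures are the closed $G_2$-structures which attain equality in Bryant's curvature inequality. We show that a compact ERP $G_2$-structure need not be locally homogeneous. We first prove that the universal cover of every compact example is invariant under an action of $\R^4$ with flat coassociative orbits. Passing to the orbit space, we then show that the cohomogeneity of the universal cover is $0$, $2$ or $3$, and that each value occurs. In cohomogeneity three we obtain infinitely many local isomorphism classes, on torus bundles whose monodromy groups are fundamental groups of closed hyperbolic 3-manifolds.
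\end{abstract}

\section{Introduction}

Let $\varphi$ be a closed $G_2$-structure on a compact 7-manifold $M$, with torsion 2-form $\tau$. Bryant \cite{Bry} proved that
\[
\int_M {\rm Scal}^2\ \le\ 3\int_M|{\rm Ric}|^2,
\]
and that equality holds exactly when
\begin{equation}\label{ERP}
d\tau=\tfrac16|\tau|^2\varphi+\tfrac16*(\tau\wedge\tau).
\end{equation}
Solutions with $\tau\not\equiv0$ are called extremally Ricci-pinched (ERP). A closed $G_2$-structure on a compact manifold is never Einstein unless it is torsion-free, and the ERP structures are those which come closest. They also generate eternal solutions of the Laplacian flow \cite{FR}. The problem is to describe the compact ones, and in the first place to decide whether they are all locally homogeneous.

Bryant \cite{Bry} found a homogeneous solution, which Cleyton and Ivanov \cite{CI} characterized by its parallel torsion. Lauret and Nicolini \cite{LN} showed that there are five left-invariant solutions on Lie groups, up to equivalence and scaling. Kath and Lauret \cite{KL} and Ball \cite{Ball} obtained compact quotients of homogeneous solutions. The work closest to ours is that of Ball, who produced ERP structures from maximal spacelike submanifolds of a quadric in $\R^{3,3}$ and found a complete, non-compact, inhomogeneous one. See Kennon \cite{Ken} for recent work. All compact examples that we know of in the literature are locally homogeneous.

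In this paper, we find out which symmetry groups can occur, reduce the equations to the orbit space, and treat each cohomogeneity in turn. This outline resembles that of Kawai \cite{Kaw}, who studied coassociative submanifolds of $\Lambda^2_-S^4$ with the method of Hsiang and Lawson \cite{HL}.

Let $V=\R^4$, with its standard volume form $\mu$. Define an inner product of signature $(3,3)$ on $\Lambda^2V^*$, and a quadric, by
\[
\alpha\wedge\beta=2\langle\alpha,\beta\rangle\mu,\qquad \HH=\{u\in\Lambda^2V^*;\ \langle u,u\rangle=-1\}.
\]
A 3-dimensional submanifold $B\subset\HH$ is spacelike if its induced metric $h$ is positive definite. It is maximal if, in addition, its mean curvature in $\HH$ vanishes. Regard the inclusion $u:B\to\Lambda^2V^*$ as a 2-form on $B\times V$ and set
\begin{equation}\label{model}
\varphi_B=\vol_h+du,\qquad L_B=\{A\in\SL(V);\ A\cdot B=B\}.
\end{equation}
For maximal $B$ this is Ball's ERP structure. First, we prove that every compact example has this symmetry.

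\begin{thm}\label{structure}
Let $(M,\varphi)$ be a compact connected ERP manifold, scaled so that $|\tau|^2=18$. Then its universal cover is isomorphic to $(B\times V,\varphi_B)$ for a complete maximal submanifold $B\subset\HH$. The automorphism group of the universal cover is $L_B\ltimes V$, and every local automorphism extends to it.
\end{thm}

Denote by $c(M)$ the codimension of the principal orbits of $L_B\ltimes V$. Thus $c(M)\le3$, and $c(M)=0$ if and only if $\varphi$ is locally homogeneous. Next, we settle the three remaining cases.

\begin{thm}[Case of cohomogeneity one]\label{one}
No compact ERP manifold has $c(M)=1$.
\end{thm}

\begin{thm}[Case of cohomogeneity two]\label{two}
There is a compact ERP manifold with $c(M)=2$. It is a $T^4$-bundle over the product of a circle and a closed surface of genus at least two.
\end{thm}

\begin{thm}[Case of cohomogeneity three]\label{three}
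There are infinitely many compact ERP manifolds with $c(M)=3$, no two of which are locally isomorphic, even after scaling. Each is a $T^4$-bundle over a closed 3-manifold and has fundamental group $\Gamma\ltimes\Z^4$, where $\Gamma\subset\SL(4,\Z)$ is isomorphic to the fundamental group of a closed hyperbolic 3-manifold.
\end{thm}

Together with the example of \cite{KL}, these results give the following.

\begin{cor}
The values of $c(M)$ on compact ERP manifolds are exactly $0$, $2$ and $3$. In particular, equality in Bryant's inequality does not imply local homogeneity.
\end{cor}

Theorem \ref{structure} turns the description of all compact ERP manifolds into a question about discrete subgroups of $\SL(4,\R)\ltimes\R^4$. We do not list all of these subgroups.

The paper is arranged as follows. Section 2 recalls the ERP condition and carries out the reduction by $V$. In Section 3, we study the coassociative foliation of a compact ERP manifold. In Section 4, we determine the automorphisms and prove Theorems \ref{structure} and \ref{one}. Section 5 contains the examples of Theorems \ref{two} and \ref{three}. The facts about reflection groups used there are collected in the appendix.

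\section{Preliminaries}

On $\R^7$, set
\[
\omega_1=e^{45}+e^{67},\qquad \omega_2=e^{46}-e^{57},\qquad \omega_3=-e^{47}-e^{56}.
\]

\begin{definition}
A {\bf $G_2$-structure} is a 3-form $\varphi$ which, in a suitable coframe at each point, is given by
\begin{equation}\label{normal}
\varphi=e^{123}+\sum_{i=1}^3e^i\wedge\omega_i .
\end{equation}
Such a coframe is declared to be oriented and orthonormal. If $d\varphi=0$, the {\bf torsion} is the unique 2-form $\tau$ with $d*\varphi=\tau\wedge\varphi$.
\end{definition}

In a coframe as in (\ref{normal}), we have
\begin{equation}\label{dual}
*\varphi=e^{4567}+e^{23}\wedge\omega_1+e^{31}\wedge\omega_2+e^{12}\wedge\omega_3 .
\end{equation}
The torsion of a closed $G_2$-structure lies in $\mathfrak g_2\subset\Lambda^2$.

\begin{lem}[{\cite[Section 4.6]{Bry}}]\label{bryant}
On a compact connected ERP manifold, $|\tau|$ is constant and $\tau^3=0$.
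\end{lem}

Scale $\varphi$ so that $|\tau|^2=18$. Since $\tau\in\mathfrak g_2$ and $\tau^3=0$, the coframe in (\ref{normal}) can be chosen so that $\tau=3\sigma$, where $\sigma=e^{45}-e^{67}$. Then $*(\tau\wedge\tau)=-18e^{123}$, and (\ref{ERP}) becomes
\begin{equation}\label{ERP2}
d\sigma=\varphi-e^{123}=\sum_ie^i\wedge\omega_i .
\end{equation}

\subsection{Reduction to the orbit space}

Let $u:B\to\Lambda^2V^*$ be a spacelike immersion of a 3-manifold, and let $e_1,e_2,e_3$ be a local orthonormal frame of $h$. The 2-forms $du(e_i)$ satisfy $du(e_i)\wedge du(e_j)=2\delta_{ij}\mu$. They therefore span the self-dual forms of a unique inner product $g_x$ on $V$ with volume form $\mu$. For exactly one orientation of $B$, an oriented frame gives the triple $\omega_1,\omega_2,\omega_3$ in some basis $e^4,\dots,e^7$ of $V^*$. We always use this orientation in (\ref{model}). It is preserved by $\SL(V)$.

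The next lemma is due to Ball \cite{Ball} and builds on Baraglia's description of semi-flat coassociative fibrations \cite{Bar}. We include the proof to fix the constants.

\begin{lem}\label{reduction}
The 3-form $\varphi_B$ is a closed $G_2$-structure with metric $h+g_x$ and torsion $\tau=\Delta_hu$, where $\Delta_h={\rm div}\,{\rm grad}$. If $B$ is maximal in $\HH$, then $\tau=3u$ and $\varphi_B$ is ERP.
\end{lem}

\begin{proof}
The form $\varphi_B$ is closed and has the shape (\ref{normal}). By (\ref{dual}), we have $*\varphi_B=\mu+*_hdu$, and hence $d*\varphi_B=\Delta_hu\wedge\vol_h$. The vector $\Delta_hu$ is normal to $B$ in $\Lambda^2V^*$, so $\Delta_hu\wedge du=0$. Thus $d*\varphi_B=\Delta_hu\wedge\varphi_B$.

A spacelike $B\subset\HH$ is maximal if and only if $\Delta_hu=3u$. In that case $u$ is anti-self-dual and $u\wedge u=-2\mu$. It follows that $|\tau|^2=18$, $*(\tau\wedge\tau)=-18\vol_h$ and $d\tau=3(\varphi_B-\vol_h)$, which is (\ref{ERP}).
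\end{proof}

Suppose that $h$ is complete and $B$ is connected. Orthogonal projection onto a positive definite 3-plane of $\Lambda^2V^*$ does not decrease the length of tangent vectors of $B$. Hence it is a covering map, and so a diffeomorphism. Thus $B\cong\R^3$ is properly embedded. If $B$ is maximal, it is also real analytic, by elliptic regularity.

A closed subgroup of ${\rm O}(3,3)$ which preserves $B$ acts properly on it. Indeed, $x\mapsto T_xB$ is an equivariant map to the symmetric space of positive definite 3-planes. For the same reason $L_B$ acts properly on $B$.

\section{Geometry of a compact ERP manifold}

In this section, $(M,\varphi)$ is compact, connected and ERP, with $|\tau|^2=18$. Set
\[
\lambda=e^{123},\qquad \mu=e^{4567}=-\tfrac12\sigma\wedge\sigma .
\]
By (\ref{ERP2}), both forms are closed. Hence the orthogonal distributions $P=\ker\mu$ and $Q=\ker\lambda$ are integrable, as Bryant observed \cite{Bry}. The leaves of $Q$ are coassociative, and a priori they need not be compact. However, since $d\lambda=0$, every 3-form $\beta$ along the leaves of $Q$ satisfies
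\begin{equation}\label{stokes}
\int_M\lambda\wedge d_Q\beta=0 ,
\end{equation}
where $d_Q$ is the leafwise exterior derivative.

Identify a small open set of $M$ with $U\times X$, where $U\subset\R^3$ is tangent to $P$ and $X$ is tangent to $Q$. We may assume that $\lambda=dx^{123}$. Then $\mu$ is a volume form on $X$ which is independent of $x\in U$, and $\sigma=\sigma(x)$ is a family of 2-forms on $X$. Write
\[
\Omega_i=\partial_i\sigma,\qquad h_{ij}=g(\partial_i,\partial_j),\qquad \partial_i=\partial/\partial x^i,
\]
where $g$ is the metric of $\varphi$. We sum over repeated indices. By (\ref{ERP2}),
\begin{equation}\label{leaf1}
d_Q\sigma=0,\qquad d_Q\Omega_i=0,\qquad \Omega_i\wedge\Omega_j=2h_{ij}\mu,\qquad\det(h_{ij})=1.
\end{equation}
Moreover, $*\varphi=\mu+h^{ij}\,i(\partial_i)\lambda\wedge\Omega_j$, and $d*\varphi=3\sigma\wedge\lambda$. The terms of the last equation with exactly two factors $dx$ give
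\begin{equation}\label{leaf2}
d_Q(h^{ij}\Omega_j)=0 .
\end{equation}

\subsection{Flatness of the coassociative leaves}

The following use of the Bochner formula is borrowed from the study of hypersymplectic structures by Fine and Yao \cite{FY}.

\begin{lem}\label{hk}
The functions $h_{ij}$ are constant along $Q$, and the leaves of $Q$ are hyperk\"ahler.
\end{lem}

\begin{proof}
Fix $x\in U$. By (\ref{leaf1}) and (\ref{leaf2}), the $G_2$-structure $dt^{123}+dt^i\wedge\Omega_i(x)$ on $\R^3\times X$ is closed and coclosed. Its metric $h_{ij}dt^idt^j+g_X$ is therefore Ricci-flat. Since $\det h=1$, this means that
\[
h:X\to\SL(3,\R)/{\rm SO}(3)\ \text{ is harmonic},\qquad {\rm Ric}_X=\tfrac14T,
\]
where $T={\rm tr}(h^{-1}dh\otimes h^{-1}dh)$ is the pull-back of the symmetric metric. The target has nonpositive curvature. Hence the Bochner formula for $e={\rm tr}\,T$ gives
\[
\tfrac12\Delta_Xe\ \ge\ \langle{\rm Ric}_X,T\rangle=\tfrac14|T|^2\ \ge\ \tfrac1{16}e^2 .
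\]
The function $e$ is four times the scalar curvature of the leaves, so it is globally defined on $M$. At a point where it attains its maximum we get $e=0$. Thus $e\equiv0$ and $h$ is constant on $X$. A constant linear combination of the $\Omega_i$ is then a closed orthonormal triple, that is, a hyperk\"ahler structure.
\end{proof}

The proof of the next lemma is a leafwise version of Sekigawa's integral formula for almost K\"ahler Einstein manifolds \cite{Sek}.

\begin{lem}\label{flat}
The leaves of $Q$ are flat, and $\sigma$ is parallel along them.
\end{lem}

\begin{proof}
We work on a leaf and write $d$ for $d_Q$. Set $\nu=-\mu$. Complete $\sigma_0=\sigma$ to a local oriented frame $\sigma_0,\sigma_1,\sigma_2$ of $\Lambda^2_-$ with $\sigma_i\wedge\sigma_j=2\delta_{ij}\nu$. With $\epsilon_{012}=1$, write
\[
\nabla\sigma_i=\epsilon_{ijk}A_j\otimes\sigma_k,\qquad F_i=dA_i-\tfrac12\epsilon_{ijk}A_j\wedge A_k .
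\]
The leaf is Ricci-flat by Lemma \ref{hk}. Hence $F_i=w_{ij}\sigma_j$ for a symmetric trace-free matrix $w$, which represents the anti-self-dual Weyl tensor up to a constant factor.

Both $G=\sigma$ and $G=F$ satisfy $dG_i=\epsilon_{ijk}A_j\wedge G_k$, the second by the Bianchi identity. For such a triple, a direct computation gives
\begin{equation}\label{CS}
d(A_1\wedge G_1+A_2\wedge G_2)=F_1\wedge G_1+F_2\wedge G_2-2A_1\wedge A_2\wedge G_0 .
\end{equation}

Consider the almost complex structure for which $\Theta=\sigma_1+i\sigma_2$ has type $(2,0)$, and set $\alpha=A_1-iA_2$. The imaginary part of $\alpha\wedge\Theta$ is $d\sigma_0$, which vanishes. Since $\alpha\wedge\Theta$ has type $(2,1)$, it vanishes entirely. Thus $\alpha$ has type $(1,0)$, the form $A_1\wedge A_2$ has type $(1,1)$, and $A_1\wedge\sigma_1+A_2\wedge\sigma_2=0$. Now (\ref{CS}) with $G=\sigma$ gives
\begin{equation}\label{w00}
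A_1\wedge A_2\wedge\sigma_0=(w_{11}+w_{22})\nu=-w_{00}\nu .
\end{equation}
Hence $A_1\wedge A_2\wedge F_0=-w_{00}^2\nu$, and (\ref{CS}) with $G=F$ gives
\[
d\beta=2\Bigl(w_{00}^2+\sum_{j=0}^2(w_{1j}^2+w_{2j}^2)\Bigr)\nu,\qquad \beta=A_1\wedge F_1+A_2\wedge F_2 .
\]
The 3-form $\beta$ is unchanged when $(\sigma_1,\sigma_2)$ is rotated, so it is defined on all of $M$. By (\ref{stokes}) and the symmetry of $w$, we obtain $w=0$. A hyperk\"ahler metric with $w=0$ is flat. Finally, the left side of (\ref{w00}) is a nonzero constant times $|\alpha|^2\nu$. Hence $\alpha=0$ and $\nabla\sigma=0$.
\end{proof}

\subsection{The action of $V$}

\begin{prop}\label{cover}
The universal cover of $(M,\varphi)$ is isomorphic to $(B\times V,\varphi_B)$ for a complete maximal $B\subset\HH$.
\end{prop}

\begin{proof}
Let $\Gamma^k_{ij}$ be the Christoffel symbols of $h$ on $U$. They are constant along $Q$ by Lemma \ref{hk}. Set
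\[
S_{ij}=\partial_i\Omega_j-\Gamma_{ij}^k\Omega_k .
\]
Differentiating $\Omega_i\wedge\Omega_j=2h_{ij}\mu$ and using $\partial_i\Omega_j=\partial_j\Omega_i$, we get $S_{ij}\wedge\Omega_k=0$. Thus the $S_{ij}$ are closed anti-self-dual forms on the leaves. They are the components of a tensor $S$ on $M$, namely the Hessian of $\sigma$ in the directions of $P$. Since the leaves are flat, $\Delta_Q|S|^2=2|\nabla^QS|^2$. By (\ref{stokes}), $S$ is parallel along the leaves.

It follows that $\Omega_j$ and $\partial_i\Omega_j$ are parallel for the flat metric $g_x$ on $\{x\}\times X$. This metric is an algebraic function of $\Omega_1,\Omega_2,\Omega_3$ and $\mu$, so $\partial_ig_x$ is parallel too. By the variation formula for the Levi-Civita connection, the connection of $g_x$ does not depend on $x$.

The metric of $M$ is locally $h(x)+g_x$, so the leaves of $P$ are totally geodesic. A complete manifold with a totally geodesic foliation whose orthogonal distribution is integrable has as universal cover the product of the universal covers of two leaves \cite{BH}. Write this cover as $B\times X$. Then $X$ is complete, flat and simply connected, and its affine structure does not depend on $x\in B$. Identify $(X,\mu)$ with $(V,\mu)$. By Lemma \ref{flat}, $\sigma(x)$ is a constant form $u(x)\in\HH$. By (\ref{leaf1}), $u$ is a spacelike immersion inducing the complete metric $h$, and $\varphi=\vol_h+du$ by (\ref{ERP2}). Lemma \ref{reduction} gives $\Delta_hu=\tau=3u$, so $B$ is maximal.
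\end{proof}

\section{Orbits of the automorphism group}

\begin{lem}\label{aut}
Let $B,B'\subset\HH$ be connected, complete and maximal. Every isomorphism from a connected open subset of $(B\times V,\varphi_B)$ to an open subset of $(B'\times V,\varphi_{B'})$ is the restriction of a map
\[
(x,y)\mapsto(A\cdot x,Ay+v),\qquad A\in\SL(V),\quad A\cdot B=B',\quad v\in V.
\]
\end{lem}

\begin{proof}
An isomorphism preserves $\tau$, and hence $P$, $Q$ and $\mu$. Locally it is therefore a product map. It is an isometry between leaves of $Q$, so its second component is $y\mapsto Ay+v$ with $A\in\SL(V)$. Since it preserves $\tau=3u$, its first component is $x\mapsto A\cdot x$. Thus $A\cdot B$ and $B'$ share an open set. Both are connected, properly embedded and analytic, so they coincide.
\end{proof}

Conversely, each map in Lemma \ref{aut} is an isomorphism. Theorem \ref{structure} now follows from Proposition \ref{cover} and Lemma \ref{aut}.

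Let $K$ be the identity component of $L_B$. Its Lie algebra is
\[
\mathfrak k=\{D\in\mathfrak{sl}(V)\cong\mathfrak{so}(3,3);\ D\cdot x\in T_xB\ \text{ for all }x\in B\},
\]
and $c(M)$ is the cohomogeneity of the $K$-action on $B$.

\begin{lem}\label{jacobi}
Let $D\in\mathfrak{sl}(V)$, and let $\xi$ be the component of the vector field $x\mapsto D\cdot x$ normal to $B$. If $|\xi|^2=-\langle\xi,\xi\rangle$ attains its maximum on $B$, then $D\in\mathfrak k$.
\end{lem}

\begin{proof}
The vector field is a Killing field of $\HH$, which has curvature $-1$. Hence $\xi$ satisfies the Jacobi equation
\[
\Delta^\perp\xi=3\xi-\sum_{i,j}\langle{\rm II}_{ij},\xi\rangle\,{\rm II}_{ij},
\]
where ${\rm II}$ is the second fundamental form of $B$ in $\HH$, written in an orthonormal frame. The normal bundle is negative definite, so
\[
\tfrac12\Delta_h|\xi|^2=|\nabla^\perp\xi|^2+3|\xi|^2+\sum_{i,j}\langle{\rm II}_{ij},\xi\rangle^2\ \ge\ 3|\xi|^2 .
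\]
The maximum of $|\xi|^2$ is therefore zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
Suppose that $K$ acts on $B$ with cohomogeneity one. The action is proper and isometric, so $B/K$ is a line, a half-line, a circle or a segment.

First, we exclude the compact cases. By the global slice theorem \cite{Ab}, $B\cong K\times_CZ$, where $C\subset K$ is a maximal compact subgroup and $Z$ is a $C$-manifold without boundary. Since $B$ is contractible, so is $Z$. If $B/K=Z/C$ were compact, then $Z$ would be compact, hence a point. This would make $K$ transitive.

The group $L_B$ normalizes $K$, so it acts isometrically on $B/K$. This action is cocompact because $M$ is compact. Hence $B/K$ is a line, and some $\gamma\in L_B$ acts on it by a nontrivial translation.

The normalizer $N$ of $\mathfrak k$ in $\SL(V)$ is a real algebraic group containing $\gamma$. The Zariski closure of $\langle\gamma\rangle$ is an abelian subgroup of $N$ with finitely many components. Thus $\gamma^m=\exp D$ for some $m\geq1$ and some $D$ with $[D,\mathfrak k]\subset\mathfrak k$. We have ${\rm Ad}(k)D-D\in\mathfrak k$ for $k\in K$, and ${\rm Ad}(\gamma^m)D=D$. The normal field $\xi$ of $D$ is therefore invariant under $K$ and under $\gamma^m$. So $|\xi|^2$ reduces to a periodic function on the line $B/K$, and it attains its maximum. By Lemma \ref{jacobi}, $D\in\mathfrak k$ and $\gamma^m\in K$. This is impossible, since $\gamma^m$ translates $B/K$.
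\end{proof}

\section{Inhomogeneous compact examples}

Give $\Lambda^2V^*$ the rational structure defined by $\Z^4\subset V$. Its quadratic form $u_{12}u_{34}-u_{13}u_{24}+u_{14}u_{23}$ is split over $\Q$, that is, it is a sum of hyperbolic planes. Any two split rational forms of rank six are isometric over $\Q$. We will use this to identify other quadratic spaces with $\Lambda^2V^*$.

\begin{lem}\label{quotient}
Let $B\subset\HH$ be connected, complete and maximal. Suppose that $\Gamma_0\subset{\rm O}(3,3)$ preserves a lattice in $\Lambda^2(\Q^4)^*$ and acts cocompactly on $B$. Then there is a torsion-free group $\Gamma\subset\SL(4,\Z)$ which maps isomorphically onto a subgroup of finite index in $\Gamma_0$. For such a group,
\[
M=(\Gamma\ltimes\Z^4)\backslash(B\times V)
\]
is a compact ERP manifold, and it is a $T^4$-bundle over $\Gamma\backslash B$.
\end{lem}

\begin{proof}
The homomorphism $\SL_4\to{\rm SO}(\Lambda^2V^*)$ is an isogeny defined over $\Q$. Isogenies map arithmetic groups to arithmetic groups \cite[Section 8]{Bor}. Hence the image of the level 3 congruence subgroup of $\SL(4,\Z)$ meets $\Gamma_0$ in a subgroup of finite index. This congruence subgroup is torsion-free, so it does not contain $-I$ and maps injectively. Let $\Gamma$ be the preimage of $\Gamma_0$ in it. Then $\Gamma$ acts on $B$ properly, freely and cocompactly, and $\varphi_B$ descends to $M$.
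\end{proof}

Both constructions below start from a symmetric integer matrix $G$ with diagonal entries $2$, and the quadratic form $q(v)={}^tvGv$. The reflections $r_i$ in the standard basis vectors are integer matrices. Those $r_i,r_j$ with $G_{ij}=0$ or $-1$ correspond to faces meeting at an angle $\pi/2$ or $\pi/3$, and those with $G_{ij}\le-3$ to disjoint faces.

\subsection{Cohomogeneity two}

We prove Theorem \ref{two}. Set
\[
G=\begin{pmatrix}2&-3&0&0\\-3&2&-1&0\\0&-1&2&-3\\0&0&-3&2\end{pmatrix}.
\]
The associated Coxeter group $W$ is the reflection group of a compact hyperbolic quadrilateral with angles $\pi/2,\pi/2,\pi/2,\pi/3$. We have
\[
2q(v)=(2v_1-3v_2)^2+(2v_4-3v_3)^2-(5v_2^2+4v_2v_3+5v_3^2).
\]
Thus $q$ has signature $(2,2)$, $\det G=21$, and $q(2,1,0,1)=0$. By Proposition \ref{maximal}, after possibly replacing $q$ by $-q$, a subgroup $W_0\subset W$ of finite index acts cocompactly on a complete maximal surface $\Sigma\subset\{q=-1\}$.

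Since $q$ is isotropic over $\Q$, it is the sum of a hyperbolic plane and a binary form $q_2$ of determinant $-21$ modulo squares. Hence $q\oplus(-q_2)$ is split, and we identify it with $\Lambda^2V^*$. The form $q_2$ is indefinite and anisotropic over $\Q$. By Pell's equation, the identity component of ${\rm SO}(q_2)$ contains an element $\varepsilon\ne1$ which preserves a lattice. It acts cocompactly on a branch $\ell$ of the hyperbola $\{-q_2=-1\}$, which is a spacelike curve. Set
\[
B=\sqrt{2/3}\;\Sigma\times\sqrt{1/3}\;\ell\ \subset\ \HH .
\]
The position vectors of $\Sigma$ and $\ell$ are eigenfunctions of the Laplacian with eigenvalues $2$ and $1$. After the scaling, both eigenvalues become $3$. Hence $B$ is complete and maximal. Apply Lemma \ref{quotient} to $W_0\times\langle\varepsilon\rangle$. Passing to a finite cover, we may assume that the base is the product of a closed oriented surface of genus at least two and a circle.

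It remains to compute $\mathfrak k$. By Lemma \ref{zariski}, it is invariant under the adjoint action of $\mathfrak{so}(2,2)\oplus\mathfrak{so}(1,1)$. Let $n_\pm\in\R^{1,1}$ be independent null vectors. Then
\[
\mathfrak{so}(3,3)=\mathfrak{sl}(2,\R)\oplus\mathfrak{sl}(2,\R)\oplus\mathfrak{so}(1,1)\oplus(\R^{2,2}\wedge n_+)\oplus(\R^{2,2}\wedge n_-)
\]
is a sum of five pairwise inequivalent irreducible modules. Thus $\mathfrak k$ is the sum of some of them.

Evaluate a summand at a point of $B$ and project to $\R^{2,2}$. Each $\mathfrak{sl}(2,\R)$ gives a 3-dimensional space, because it acts locally transitively on $\{q=-1\}$. Each of the last two summands gives all of $\R^{2,2}$. The tangent space of $B$ projects to a 2-dimensional space, so none of these four summands lies in $\mathfrak k$. On the other hand, $\mathfrak{so}(1,1)$ is tangent to $\ell$. Hence $\mathfrak k=\mathfrak{so}(1,1)$ and $c(M)=2$. \qed

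\subsection{Cohomogeneity three}

We prove Theorem \ref{three}. For an integer $a\ge3$, set
\[
G_a=\begin{pmatrix}2I_3&-C\\-{}^tC&2I_3\end{pmatrix},\qquad C=\begin{pmatrix}1&a&0\\0&1&3\\3&0&1\end{pmatrix},
\]
and denote the quadratic form by $q_a$. The Coxeter group $W$ of $G_a$ does not depend on $a$. Its six generators correspond to the faces of a cube, with opposite pairs $(1,5)$, $(2,6)$, $(3,4)$. The three edges $(1,4)$, $(2,5)$, $(3,6)$ have dihedral angle $\pi/3$, and the other nine have angle $\pi/2$.

Every vertex lies on at most one edge of angle $\pi/3$, and each of the three belts of four faces contains such an edge. By Andreev's theorem \cite{An}, the cube is realized by a compact polyhedron in hyperbolic 3-space, a Lambert cube. Thus $W$ is a cocompact lattice in ${\rm Isom}(H^3)$. Let $\rho_a:W\to{\rm O}(q_a)$ be the integral representation defined by $G_a$.

\begin{lem}\label{split}
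The form $q_a$ is split over $\Q$ for infinitely many $a$, for example for $a=6,\ 141,\ 3246$.
\end{lem}

\begin{proof}
For $(v,w)\in\Q^3\oplus\Q^3$, we have
\[
2q_a(v,w)=|2w-{}^tCv|^2-{}^tvRv,\qquad R=C\,{}^tC-4I_3=\begin{pmatrix}a^2-3&a&3\\a&6&3\\3&3&6\end{pmatrix}.
\]
It is enough to show that $R$ is rationally congruent to $I_3$. We compute $\det R=3(a+3)(7a-15)$.

The equation $7t^2-3s^2=4$ has infinitely many solutions in positive integers. Indeed, $(s,t)=(1,1)$ is one. Every solution has $s\equiv t\pmod2$ and gives the larger solution $\bigl(\frac{5s+7t}2,\frac{3s+5t}2\bigr)$. For any solution, set $a=9t^2-3$. Then $\det R=(27st)^2$. The lower right $2\times2$ block of $R$ has determinant $27$, so $R$ is rationally congruent to
\[
\begin{pmatrix}6&3&0\\3&6&0\\0&0&27s^2t^2\end{pmatrix}.
\]
This is the Gram matrix of the basis $(1,1,2)$, $(2,-1,1)$, $st\,(3,3,-3)$ of $\Q^3$.
\end{proof}

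Take $a$ as in Lemma \ref{split}. By Proposition \ref{maximal}, we may identify one of $\pm q_a$ with $\Lambda^2V^*$ over $\Q$ in such a way that there is a complete maximal $B_a\subset\HH$ with the following properties. The group $\rho_a(W)$ preserves $B_a\cup-B_a$, and a subgroup of index at most two acts cocompactly on $B_a$. Lemma \ref{quotient} gives a compact ERP manifold $M_a$. Its monodromy group $\Gamma$ is isomorphic to a torsion-free subgroup of finite index in $W$, and so to the fundamental group of a closed hyperbolic 3-manifold.

\begin{lem}\label{trivial}
For $B=B_a$ we have $\mathfrak k=0$. Hence $c(M_a)=3$.
\end{lem}

\begin{proof}
A linear vector field is tangent to $B_a$ if and only if it is tangent to $-B_a$. Thus $\rho_a(W)$ normalizes $\mathfrak k$. By Lemma \ref{zariski}, $\mathfrak k$ is an ideal of the simple Lie algebra $\mathfrak{so}(3,3)$. It is a proper ideal, because $\mathfrak{so}(3,3)$ acts locally transitively on the 5-manifold $\HH$.
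\end{proof}

\begin{lem}\label{distinct}
Each local isomorphism class contains $M_a$ for only finitely many $a$.
\end{lem}

\begin{proof}
All the $M_a$ have $|\tau|^2=18$, so no rescaling can intervene. Suppose that infinitely many of them are locally isomorphic. By Lemma \ref{aut}, we may conjugate the corresponding $\rho_a$ so that all the $B_a$ equal one submanifold $B$. The stabilizer $L$ of $B\cup-B$ in ${\rm O}(3,3)$ is discrete by Lemma \ref{trivial}, and it acts properly on $B\cup-B$. It therefore contains each $\rho_a(W)$ with finite index.

In particular, $L$ has a normal subgroup of finite index which is isomorphic to a torsion-free cocompact lattice in ${\rm Isom}(H^3)$. By Mostow rigidity, the conjugation action on this subgroup defines a homomorphism $j:L\to{\rm Isom}(H^3)$. Its kernel is finite, and its image is a cocompact lattice. Since $W$ has no nontrivial finite normal subgroup, $j\circ\rho_a$ embeds $W$ as a lattice. By Mostow rigidity again, the translation length of $j(\rho_a(r_1r_5))$ does not depend on $a$.

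Only finitely many conjugacy classes of $L$ have a given translation length. But ${\rm tr}\,\rho_a(r_1r_5)=a^2+2$ is unbounded, which is a contradiction.
\end{proof}

Lemmas \ref{split}, \ref{trivial} and \ref{distinct} prove Theorem \ref{three}. \qed

\appendix
\section{Reflection groups and maximal submanifolds}

Let $p\in\{2,3\}$, and let $W$ be the reflection group of a compact Coxeter polyhedron in $H^p$ with $2p$ faces. Let $G$ be a symmetric matrix with the following entries:
\begin{itemize}
\item $G_{ii}=2$;
\item $G_{ij}=-2\cos(\pi/m_{ij})$ if the faces $i$ and $j$ meet at the angle $\pi/m_{ij}$;
\item $G_{ij}<-2$ if they are disjoint.
\end{itemize}
Assume that $q(v)={}^tvGv$ has signature $(p,p)$, and that the graph with an edge $ij$ whenever $G_{ij}<0$ is connected. With $v_1,\dots,v_{2p}$ the standard basis, the reflections $r_i(v_j)=v_j-G_{ij}v_i$ define a representation $\rho:W\to{\rm O}(q)$. It is discrete and faithful by the theorem of Tits and Vinberg \cite{Vin}. The idea of building spacetimes from such groups is taken from Lee and Marquis \cite{LM}.

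We use the following two results.
\begin{enumerate}
\item[(a)] (Danciger, Gu\'eritaud, Kassel, Lee and Marquis \cite{DGKLM}.) A representation of a word hyperbolic Coxeter group as a reflection group is $P_1$-Anosov if its Cartan matrix satisfies $G_{ij}G_{ji}>4$ whenever $r_ir_j$ has infinite order. For $\rho$, this gives an equivariant topological embedding of $\partial W=S^{p-1}$ in the projectivized null cone of $q$, in which distinct points are never orthogonal.
\item[(b)] (Seppi, Smith and Toulisse \cite{SST}.) Let $\Lambda$ be a topological $(p-1)$-sphere in the projectivized null cone, any three distinct points of which span a subspace of signature $(2,1)$. Then $\Lambda$ is the asymptotic boundary of a unique complete maximal spacelike $p$-dimensional submanifold of $\{q=-1\}/\pm1$.
\end{enumerate}

\begin{prop}\label{maximal}
After possibly replacing $q$ by $-q$, there is a complete maximal spacelike submanifold $B\cong\R^p$ of $\{q=-1\}$ such that $\rho(W)$ preserves $B\cup-B$. The stabilizer of $B$ in $W$ acts cocompactly on it.
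\end{prop}

\begin{proof}
Let $\Lambda$ be the sphere given by (a). Three distinct points of $\Lambda$ span a subspace of signature $(2,1)$ or $(1,2)$. The space of unordered triples of distinct points of $S^{p-1}$ is connected, so only one signature occurs. We choose the sign of $q$ so that it is $(2,1)$. The submanifold given by (b) is invariant under $W$, by uniqueness. Let $B$ be a component of its preimage in $\{q=-1\}$.

As in Section 2.1, $B\cong\R^p$, and the stabilizer of $B$ acts properly on it. A torsion-free subgroup $\Gamma$ of finite index in the stabilizer acts freely. This subgroup is the fundamental group of a closed hyperbolic $p$-manifold, so $H_p(\Gamma\backslash B;\Z_2)=H_p(\Gamma;\Z_2)\ne0$. Hence $\Gamma\backslash B$ is compact.
\end{proof}

Results of the following kind are due to Benoist and de la Harpe \cite{BdH}. We give a short proof for our case.

\begin{lem}\label{zariski}
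The Zariski closure of $\rho(W)$ has Lie algebra $\mathfrak{so}(q)$.
\end{lem}

\begin{proof}
Let $\mathfrak g\subset\mathfrak{so}(q)=\Lambda^2\R^{2p}$ be this Lie algebra. It is invariant under $W$. Choose $i,j$ with $G_{ij}<-2$. The element $r_ir_j$ has infinite order and fixes the orthogonal complement of the plane spanned by $v_i$ and $v_j$. Hence $v_i\wedge v_j\in\mathfrak g$.

Suppose that $I\supset\{i,j\}$ is a connected set of vertices whose span $E$ satisfies $\Lambda^2E\subset\mathfrak g$. Let $k\notin I$ be adjacent to $I$, and set
\[
Z=\{z\in E;\ v_k\wedge z\in\mathfrak g\}.
\]
Applying $1-r_k$ to $\Lambda^2E$ shows that $Z$ contains the hyperplane $E\cap v_k^\perp$ of $E$. For $l\in I$, we have $r_l(v_k\wedge z)\equiv v_k\wedge r_lz$ modulo $\Lambda^2E$, so $Z$ is invariant under $r_l$.

The radical of $E$ has codimension at least two. Hence $Z$ is not orthogonal to $v_l$ for some $l\in I$, and then $v_l\in Z$ by invariance. Since $I$ is connected, $Z=E$. Thus $k$ can be added to $I$, and the lemma follows by induction.
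\end{proof}

\end{document}
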